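\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint,geometry}
\usepackage[colorlinks,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\e}{\varepsilon}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\med}{\operatorname{med}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\step}[1]{\medskip\noindent\textit{Step} #1.}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypo}{Hypothesis}[section]
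\newtheorem{definition}{Definition}[section]

\title{Quantitative homogenization of the degenerate $p$-Laplacian:\\ bounded correctors and the sharp rate for the Dirichlet problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the stochastic homogenization of operators of $p$-Laplace type, with no regularization at zero gradient, whose coefficients are functions of a Gaussian field with integrable correlations. All exponents $1<p<\infty$ are covered. We first show that the homogenized operator has the full ellipticity of the $p$-Laplacian. We then prove that in dimensions $d\ge3$ the corrector and the flux corrector are stationary, with stretched exponential moments. We also prove that the error in the two-scale expansion for the Dirichlet problem is of order $\e^{1/2}$ in the natural energy distance, and that this rate is sharp. For $d=2$ the same bounds hold with an arbitrarily small loss in the exponents. The proofs never linearize the equation and use no information on the critical set of the correctors.
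\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Power-law media and homogenization}

In a power-law conductor the flux is homogeneous of degree $p-1$ in the field. If such materials are mixed at a small scale $\e$, the potential solves an equation of the form
\begin{equation}\label{e.model}
-\nabla\cdot\big(A(\tfrac x\e)|\nabla u_\e|^{p-2}\nabla u_\e\big)=f .
\end{equation}
Let $A$ be stationary, ergodic, and bounded between two positive constants. Then $u_\e$ converges to the solution of a deterministic equation $-\nabla\cdot\bar a(\nabla\bar u)=f$, see \cite{DMM,JKO,Pankov}. The oscillations of $\nabla u_\e$ are described by the correctors $\phi_\xi$, through the two-scale expansion $\nabla u_\e\approx\nabla\bar u+\nabla\phi_{\nabla\bar u}(\frac\cdot\e)$, see \cite{DMD}.

A quantitative theory has to answer three questions. Is $\bar a$ as elliptic as the $p$-Laplacian? How fast do the correctors grow? How large is the error in the two-scale expansion? This article answers them for Gaussian media.

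\subsection{Earlier quantitative results}

For linear equations the three answers are known \cite{GO,GNO,AKM}. The homogenized matrix is uniformly elliptic. Correctors are bounded if $d\ge3$ and grow like $\log^{1/2}|x|$ if $d=2$. For $d\ge3$, the error on the gradient is of order $\e$ in the whole space, and of order $\e^{1/2}$ in a bounded domain because of the boundary layer. For uniformly elliptic nonlinear equations ($p=2$), algebraic rates and large-scale regularity are due to Armstrong and Smart \cite{AS} and to Armstrong, Ferguson and Kuusi \cite{AFK}. Optimal rates are due to Fischer and Neukamm \cite{FN}.

The closest work to ours is that of Clozeau and Gloria \cite{CG}. They obtained optimal corrector bounds and two-scale expansions in Gaussian media for the regularized law $A(x)(1+|\xi|^{p-2})\xi$ with $p\ge2$, provided $p<\frac{2(d-1)}{d-3}$ when $d\ge4$. The regularization is essential to their method, and they single out its removal as a very challenging problem \cite[Section~3.3.2]{CG}.

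For degenerate equations, the available results concern periodic media. Koch and Sch\"affner \cite{KS} proved uniform Calder\'on--Zygmund estimates. The convergence rates of \cite{WXZ} are conditional on the strong monotonicity of $\bar a$. We do not know of earlier bounds of optimal order for \eqref{e.model} in random media when $p\ne2$ and $d\ge2$.

\subsection{The difficulties caused by degeneracy}

The optimal estimates in \cite{FN,CG} come from differentiating the corrector with respect to the randomness. For \eqref{e.model}, this leads to a linear equation whose coefficients are of size $|\xi+\nabla\phi_\xi|^{p-2}$. On the critical set $\{\xi+\nabla\phi_\xi=0\}$ they vanish if $p>2$ and are infinite if $p<2$. This set is understood in the plane \cite{AlS}. For $d\ge3$, even unique continuation for the constant-coefficient $p$-Laplacian is a long-standing question, see \cite{Mer}. The theory of degenerate linear equations \cite{AD,BFO,GQ} does not apply, since it takes the statistics of the degeneracy as an input.

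The same obstacle appears at the homogenized level. For $p>2$, general arguments only give $(\bar a(\xi)-\bar a(\xi'))\cdot(\xi-\xi')\gtrsim|\xi-\xi'|^p$, which allows $D\bar a(\xi)$ to be singular at $\xi\neq0$. For $p<2$ they only give the H\"older continuity of $\bar a$. Whether more is true is discussed in \cite{CS,CG,KS}.\footnote{Homogeneity does not settle the matter, contrary to what is suggested in \cite[Section~1.2]{CG}. For $p>2$ the map $\xi\mapsto(|\xi_i|^{p-2}\xi_i)_i$ is homogeneous and satisfies the displayed lower bound, but it is not strongly monotone.} For regularized laws, a positive answer is given in \cite{CG} under statistical isotropy, and in periodic media under an assumption on the critical set.

The results are stated in Section~\ref{sec:main}. Section~\ref{sec:strat} explains the method and its limits, and Sections~\ref{sec:def}--\ref{sec:2s} contain the proofs.

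\section{Main results}\label{sec:main}

\subsection{Assumptions and qualitative homogenization}

Fix $d\ge2$, $n\ge1$, $1<p<\infty$, $\Lambda\ge1$ and $\alpha>0$. Let $p'=\frac p{p-1}$, and let $V_s(\xi):=|\xi|^{\frac s2-1}\xi$ for $1<s<\infty$.

\begin{hypo}\label{h.op}
The map $a:\R^n\times\R^d\to\R^d$ is positively homogeneous of degree $p-1$ in its second variable, and for all $g,g'\in\R^n$ and $\xi,\xi'\in\R^d$,
\begin{align}
(a(g,\xi)-a(g,\xi'))\cdot(\xi-\xi')&\ge\Lambda^{-1}(|\xi|+|\xi'|)^{p-2}|\xi-\xi'|^2,\label{e.mon}\\
|a(g,\xi)-a(g,\xi')|&\le\Lambda(|\xi|+|\xi'|)^{p-2}|\xi-\xi'|,\label{e.cont}\\
|a(g,\xi)-a(g',\xi)|&\le\Lambda|g-g'||\xi|^{p-1}.\label{e.lip}
\end{align}
\end{hypo}

\begin{hypo}\label{h.law}
The medium is $G=m*W$, where $W$ is an $\R^n$-valued white noise on $\R^d$ and $m\in C^1(\R^d)$ satisfies $|m(x)|+|\nabla m(x)|\le\Lambda(1+|x|)^{-d-\alpha}$.
\end{hypo}

These hypotheses are in force throughout. They cover \eqref{e.model} when $A$ is a Lipschitz function of $G$ with values in a compact subset of $(0,\infty)$, as well as anisotropic and non-variational laws. The class of Gaussian fields is that of \cite{CG}, with a bound on $\nabla m$ added.

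Constants $C$, and those implicit in $\lesssim$ and $\sim$, depend on $d,n,p,\Lambda,\alpha$, and on the exponent $\kappa$ and the domain $U$ where these occur. For a random variable $F$ we write
\[
F=\cO(A)\quad\text{if}\quad\|F\|_{L^q(\Omega)}\le Cq^CA\ \text{ for all }q\ge1 .
\]
Equivalently, $|F|/A$ has a bounded stretched exponential moment.

We recall the qualitative theory \cite{DMM,JKO,Pankov}. If $P\in L^p(\Omega)$ is curl-free, $Q\in L^{p'}(\Omega)$ is divergence-free, and the pair is stationary and ergodic, then
\begin{equation}\label{e.orth}
\E[P\cdot Q]=\E[P]\cdot\E[Q].
\end{equation}
For each $\xi\in\R^d$ there is a unique stationary centered gradient field $\nabla\phi_\xi\in L^p(\Omega)$ such that the flux $q_\xi:=a(G,\xi+\nabla\phi_\xi)$ is divergence-free. The homogenized law $\bar a(\xi):=\E[q_\xi]$ is a strictly monotone homeomorphism of $\R^d$, homogeneous of degree $p-1$, and
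\[
\bar a(\xi)\cdot\xi\sim\E|\xi+\nabla\phi_\xi|^p\sim|\xi|^p,\qquad|\bar a(\xi)|\sim|\xi|^{p-1}.
\]
The same facts hold for periodic coefficients, with cell averages in place of expectations. A flux corrector is a skew-symmetric matrix field $\sigma_\xi$ such that $\nabla\cdot\sigma_\xi=q_\xi-\bar a(\xi)$.

\subsection{Quantitative results}

The first result says that the $p$-Laplace structure survives homogenization.

\begin{theorem}[Ellipticity of the homogenized operator]\label{th.struct}
The map $\bar a$ satisfies \eqref{e.mon} and \eqref{e.cont}, with $\Lambda$ replaced by a constant $C$. Moreover, for all $\xi,\xi'\in\R^d$,
\[
\E\big|V_p(\xi+\nabla\phi_\xi)-V_p(\xi'+\nabla\phi_{\xi'})\big|^2\sim|V_p(\xi)-V_p(\xi')|^2 .
\]
\end{theorem}

To state the corrector bounds, set
\begin{equation}\label{e.beta}
r:=\max\{p,p'\},\qquad\beta:=1+\frac{d-2}r\in[1,\tfrac d2].
\end{equation}

\begin{theorem}[Corrector bounds]\label{th.corr}
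Let $|\xi|=1$ and $0<\kappa<1$.
\begin{itemize}
\item[(i)] We have $\int_{B_1}|\nabla\phi_\xi|^p=\cO(1)$.
\item[(ii)] Let $\psi$ be $1$-Lipschitz and vanish outside $B_1$, and let $\psi_R=R^{-d}\psi(\frac\cdot R)$ with $R\ge1$. Then
\[
\int\psi_R\nabla\phi_\xi=\cO(R^{-\beta+\kappa}),\qquad\int\psi_R\,(q_\xi-\bar a(\xi))=\cO(R^{-\beta+\kappa}).
\]
The second average if $p\ge2$, and the first if $p\le2$, is even $\cO(R^{-\frac d2}\log^C(2+R))$.
\item[(iii)] If $d\ge3$, then $\phi_\xi$ and $\sigma_\xi$ can be chosen stationary, and
\[
\|\phi_\xi\|_{L^p(B_1)}+\|\sigma_\xi\|_{L^{p'}(B_1)}=\cO(1).
\]
If $d=2$, they can be chosen so that $\|\phi_\xi\|_{L^p(B_1(x))}+\|\sigma_\xi\|_{L^{p'}(B_1(x))}=\cO((1+|x|)^\kappa)$ for all $x$.
\end{itemize}
\end{theorem}

Let now $U$ be a bounded Lipschitz domain, $u_0\in W^{1,p}(U)$ and $f\in W^{-1,p'}(U)$. For $0<\e\le1$, let $u_\e,\bar u\in u_0+W^{1,p}_0(U)$ solve
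\[
-\nabla\cdot a\big(G(\tfrac\cdot\e),\nabla u_\e\big)=f,\qquad-\nabla\cdot\bar a(\nabla\bar u)=f\qquad\text{in }U.
\]
The map $\xi\mapsto\nabla\phi_\xi(0)\in L^p(\Omega)$ is continuous, so it has a version that is jointly measurable in $\xi$ and in the sample. We extend this version by stationarity. The two-scale expansion error
\[
\mathcal E_\e:=\E\int_U\Big|V_p(\nabla u_\e(x))-V_p\big(\nabla\bar u(x)+\nabla\phi_{\nabla\bar u(x)}(\tfrac x\e)\big)\Big|^2dx
\]
is then well defined.

\begin{theorem}[Sharp two-scale expansion]\label{th.2s}
If $V_p(\nabla\bar u)\in H^1(U)$, then for every $\kappa>0$,
\begin{equation}\label{e.2s}
\mathcal E_\e^{\frac12}\le C\,\|V_p(\nabla\bar u)\|_{H^1(U)}\times
\begin{cases}\e^{\frac12}&\text{if }d\ge3,\\ \e^{\frac12-\kappa}&\text{if }d=2.\end{cases}
\end{equation}
Conversely, let $U=(0,1)^d$, $f=0$ and $u_0=\xi\cdot x$, and assume $\nabla\phi_\xi\not\equiv0$. Then there is $c>0$ such that $\mathcal E_\e^{1/2}\ge c\,\e^{1/2}$ for all $0<\e\le1$.
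\end{theorem}

We add a few comments.
\begin{itemize}
\item There is no restriction linking $p$ and $d$, no isotropy assumption, and no assumption on the critical points of $\phi_\xi$ or of $\bar u$.
\item For $d\ge3$, Theorem~\ref{th.corr}(iii) gives the same growth as in the linear theory.
\item The distance in $\mathcal E_\e$ is the one attached to the monotonicity condition \eqref{e.mon}. For $p\ge2$ it controls the $p$-th power of the error in $L^p$. For $p=2$ and $d\ge3$, \eqref{e.2s} is the familiar bound by $\e^{1/2}\|\nabla\bar u\|_{H^1(U)}$.
\item The condition $V_p(\nabla\bar u)\in H^1$ is the natural second-order regularity for equations of $p$-Laplace type. By Theorem~\ref{th.struct} and difference quotients, it always holds in the interior when $f=0$.
\item For \eqref{e.model}, we have $\nabla\phi_\xi\not\equiv0$ whenever $\xi\neq0$ and $A$ is not constant. So the lower bound holds for every $p$.
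\item The proof of Theorem~\ref{th.struct} only uses that $m$ and $|x|\nabla m$ belong to $L^2(\R^d)$. It therefore covers many fields with long-range correlations.
\end{itemize}

\section{Strategy of the proof and limitations}\label{sec:strat}

\subsection{Exchanging gradient and flux}

The following convention lets us treat all exponents at once.
\begin{itemize}
\item If $p\ge2$, we set $b=a$, and we denote by $X$ the gradient of a solution and by $Y$ its flux.
\item If $p<2$, we set $b(g,\cdot)=a(g,\cdot)^{-1}$, and we denote by $X$ the flux and by $Y$ the gradient.
\end{itemize}
In both cases $Y=b(G,X)$, and $b$ satisfies Hypothesis~\ref{h.op} with the exponent $r\ge2$ (Lemma~\ref{l.inv}). A vector field is \emph{of type $X$} if it is curl-free when $p\ge2$, or divergence-free when $p<2$. It is \emph{of type $Y$} if it satisfies the other constraint.

In the proofs, correctors are labelled by the mean of $X$. Thus $(X_\xi,Y_\xi)$ is the stationary solution with $\E[X_\xi]=\xi$, and $\bar b(\xi):=\E[Y_\xi]$ is $\bar a(\xi)$ or $\bar a^{-1}(\xi)$. We write $V=V_r$ and
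\[
\sV(X,Y):=(V_r(X),V_{r'}(Y)),\qquad\sV_\xi:=\sV(X_\xi,Y_\xi),\qquad\Phi_X(Z):=|X|^{r-2}|Z|^2+|Z|^r .
\]
Note that $\Phi_X(Z)\sim|V(X+Z)-V(X)|^2$.

Scales $\ell,\ell',L$ are powers of $2$, and sums over scales are dyadic. We denote by $[F]_\ell=\rho_\ell*F$ the mollification of $F$ at scale $\ell$. The mollifier and the elementary inequalities that we use are in Appendix~\ref{app}.

\subsection{General strategy and auxiliary results}

The quantity that behaves well is $\sV$. It controls averages of $Y$ in a Lipschitz way, but $X$ is only a H\"older function of $\sV$, of exponent $\frac2r$. The argument has three parts.

\medskip\noindent\textbf{Deforming the law.} A linear change of variables maps correctors to correctors, and it changes $\E[X]$ and $\E[Y]$ explicitly. It also changes the law of the medium. But the deformed Gaussian field can be coupled with an undeformed one so that the two are close at every point. An energy estimate then gives Theorem~\ref{th.struct}. The idea of deforming the law to study an effective quantity comes from Bakhtin and Dow \cite{BD1,BD2}, who used shears to prove the differentiability of shape functions.

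\medskip\noindent\textbf{Concentration.} Up to a logarithm, $\sV_\xi$ is a Lipschitz function of the white noise, with values in $L^2$. We use this in the following form.

\begin{definition}\label{d.conc}
A random field $\mathsf U$ is $(R,t,\Delta)$-\emph{concentrated} if the following holds for every event $\cA$ with $\Pp[\cA]\ge\frac14$. With probability at least $1-2e^{-t}$, the sample $\omega$ has a \emph{partner} $\omega'\in\cA$ such that $\|\mathsf U(\omega)-\mathsf U(\omega')\|_{L^2(B_R)}\le\Delta$.
\end{definition}

\begin{proposition}\label{p.conc}
Let $|\xi|,|\xi'|\le2$, $R\ge1$ and $t\ge\log(2+R)$. Then $(\sV_\xi,\sV_{\xi'})$ is $(R,t,Ct^C)$-concentrated.
\end{proposition}

The point is that the distance $Ct^C$ is independent of the volume of $B_R$, up to logarithms. Gaussian concentration is used for linear equations in \cite{FO}. We close the estimate with the small gain given by hole-filling, as in \cite{CG}.

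\medskip\noindent\textbf{Coercivity in the large.} We need a substitute for a lower bound on the weight $|X_\xi|^{r-2}$. Consider the differences $Y_{\xi'}-Y_\xi$ for $\xi'$ close to $\xi$. They are fields of type $Y$ whose energy is of order $|\xi'-\xi|^2$. By Theorem~\ref{th.struct}, their means are of order $|\xi'-\xi|$ and reach every direction. Testing with them at all scales gives the following inequality, in which
\[
\gamma:=\tfrac2r\big(1-\tfrac2d\big).
\]

\begin{proposition}\label{p.coer}
Let $\kappa>0$, $|\xi|=1$ and $L\ge1$. There is an event $\cG$ with $\Pp[\cG^c]\le\frac14L^{-d}$ on which, for all $Z\in L^r(B_{10L})^d$ of type $X$ and all $\Xi\in H^1_0(B_L)^d$,
\begin{equation}\label{e.coer}
\Big|\fint_{B_L}\Xi\cdot Z\Big|\le CL^\kappa\Big(\fint_{B_L}|\nabla\Xi|^2\Big)^{\frac12}(Ls+s^\gamma),\qquad s^2:=\fint_{B_{10L}}\Phi_{X_\xi}(Z).
\end{equation}
\end{proposition}

Without the factor $L^\kappa$ and the term $s^\gamma$, this would be the Poincar\'e inequality of a uniformly elliptic medium. The term $s^\gamma$ accounts for possible critical regions, and it carries no factor $L$. The estimate is a nonlinear relative of the coarse-grained Poincar\'e inequality of Armstrong and Kuusi \cite{AK}.

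Applying \eqref{e.coer} to the difference between a corrector and its partner gives Theorem~\ref{th.corr}. Applying it to the error of a localized two-scale expansion, of the kind introduced in \cite{DMD}, gives Theorem~\ref{th.2s}.

\subsection{Limitations}

The following points, known for the regularized law \cite{CG}, are not proved here.
\begin{itemize}
\item We do not obtain the rate $\e$ in the absence of a boundary. It would require bounds on $\phi_\xi-\phi_{\xi'}$ that are linear in $|\xi-\xi'|$.
\item We obtain the central limit scaling, up to a logarithm, for averages of $Y$ only. For $X$ the exponent $\beta$ is smaller than $\frac d2$ when $p\neq2$ and $d\ge3$. It still exceeds the threshold $1$ needed for bounded correctors.
\item For $d=2$ we lose a small power instead of $\log^{1/2}$.
\item Theorem~\ref{th.2s} is an estimate in expectation, and we only treat scalar equations.
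\end{itemize}
Gaussianity is used twice, for the coupling in Section~\ref{sec:def} and for isoperimetry in Section~\ref{sec:conc}.

\section{Deformation of the law: Proof of Theorem~\ref{th.struct}}\label{sec:def}

Set $\sd(\xi,\xi'):=\|\sV_\xi-\sV_{\xi'}\|_{L^2(\Omega)}$. This distance satisfies the triangle inequality, and by \eqref{e.equiv} and \eqref{e.orth},
\begin{equation}\label{e.d}
\sd(\xi,\xi')^2\sim(\bar b(\xi)-\bar b(\xi'))\cdot(\xi-\xi').
\end{equation}
In the first three steps we fix $|\xi|=1$ and write $\eta=\bar b(\xi)$, so that $\eta\cdot\xi\sim|\eta|\sim1$.

\step1 For every matrix $N$ with $\tau:=|N-\Id|\le\frac14$,
\begin{equation}\label{e.deform}
\sd\big(N\xi,\bar b^{-1}(N^{-T}\eta)\big)\lesssim\tau .
\end{equation}
Let $M=N^T$ if $X$ is a gradient, and $M=N^{-1}$ if $X$ is a flux. In both cases the fields
\[
X^N(x):=NX_\xi(Mx),\qquad Y^N(x):=N^{-T}Y_\xi(Mx)
\]
are of type $X$ and $Y$ respectively. Their means are $N\xi$ and $N^{-T}\eta$.

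The field $W^M:=|\det M|^{1/2}W(M\cdot)$ is a white noise, and $G(M\cdot)=(|\det M|^{1/2}m(M\cdot))*W^M$. Define $G^\sharp:=m*W^M$. It has the same law as $G$, and
\[
\E|G^\sharp(x)-G(Mx)|^2\lesssim\big\|m-|\det M|^{\frac12}m(M\cdot)\big\|^2_{L^2}\lesssim\tau^2\big(\|m\|^2_{L^2}+\||x|\nabla m\|_{L^2}^2\big)\lesssim\tau^2 .
\]
By \eqref{e.cont} and \eqref{e.lip},
\[
|Y^N-b(G^\sharp,X^N)|\le\vartheta|X^N|^{r-1},\qquad\vartheta:=C\big(\tau+|G^\sharp-G(M\cdot)|\big).
\]
Gaussian moment bounds, H\"older's inequality and \eqref{e.meyersE} give $\E[\vartheta^2|X^N|^r]\lesssim\tau^2$.

Let $\sV^\sharp_\zeta$ be the analogue of $\sV_\zeta$ for the medium $G^\sharp$. All these fields are jointly stationary and ergodic under translations of $W^M$. By \eqref{e.pert} and \eqref{e.orth}, for every $\zeta\in\R^d$,
\[
\E\big|\sV(X^N,Y^N)-\sV^\sharp_\zeta\big|^2\lesssim\big|(N^{-T}\eta-\bar b(\zeta))\cdot(N\xi-\zeta)\big|+\tau^2 .
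\]
The first term on the right vanishes both for $\zeta=N\xi$ and for $\zeta=\bar b^{-1}(N^{-T}\eta)$. The triangle inequality yields \eqref{e.deform}.

\step2 There is $c>0$ such that
\begin{equation}\label{e.two}
\sd(\xi,\xi')\lesssim|\xi'-\xi|\ \text{ if }|\xi'-\xi|\le c,\qquad
\sd(\xi,\xi')\lesssim|\bar b(\xi')-\eta|\ \text{ if }|\bar b(\xi')-\eta|\le c .
\end{equation}
For small $\zeta\perp\eta$, the matrix $N=\Id+\frac{\zeta\otimes\eta}{\eta\cdot\xi}$ satisfies $N\xi=\xi+\zeta$ and $N^{-T}\eta=\eta$. So \eqref{e.deform} gives $\sd(\xi+\zeta,\xi)\lesssim|\zeta|$.

For small $\zeta\perp\xi$, define instead $N^{-T}=\Id+\frac{\zeta\otimes\xi}{\eta\cdot\xi}$. Then $N\xi=\xi$ and $N^{-T}\eta=\eta+\zeta$, so $\sd(\xi,\bar b^{-1}(\eta+\zeta))\lesssim|\zeta|$.

Radial directions are handled by the identity $\sV_{t\xi}=t^{r/2}\sV_\xi$. Every $\xi'$ near $\xi$ can be written as $t(\xi+\zeta)$ with $\zeta\perp\eta$ and $|t-1|+|\zeta|\lesssim|\xi'-\xi|$. Every $\eta'$ near $\eta$ can be written as $t^{r-1}(\eta+\zeta)$ with $\zeta\perp\xi$ and $|t-1|+|\zeta|\lesssim|\eta'-\eta|$. This proves \eqref{e.two}.

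\step3 If $|\xi'-\xi|\le c$, then $\sd(\xi,\xi')\gtrsim|\xi'-\xi|$.

For $0<\theta\le1$, define $\xi''$ by $\bar b(\xi'')=\eta+\theta(\xi'-\xi)$. By \eqref{e.orth}, \eqref{e.young} and the second bound in \eqref{e.two},
\[
\theta|\xi'-\xi|^2=\E\big[(Y_{\xi''}-Y_\xi)\cdot(X_{\xi'}-X_\xi)\big]\le C\sd(\xi,\xi')^2+C\sd(\xi,\xi'')^2\le C\sd(\xi,\xi')^2+C\theta^2|\xi'-\xi|^2 .
\]
It suffices to take $\theta$ small.

\step4 Conclusion.

Let $\xi,\xi'$ be arbitrary with $|\xi'|\le|\xi|$. If $|\xi-\xi'|\le c|\xi|$, Steps 2 and 3 and homogeneity give $\sd(\xi,\xi')\sim|V(\xi)-V(\xi')|$. Otherwise this equivalence follows from
\[
|\xi|^r\lesssim|\xi-\xi'|^r\le\E|X_\xi-X_{\xi'}|^r\lesssim\sd(\xi,\xi')^2\lesssim|\xi|^r .
\]
With \eqref{e.d}, we obtain \eqref{e.mon} for $\bar b$ with exponent $r$. Next, \eqref{e.dY} and H\"older's inequality give
\begin{equation}\label{e.Ydiff}
|\bar b(\xi)-\bar b(\xi')|\le\|Y_\xi-Y_{\xi'}\|_{L^{r'}(\Omega)}\lesssim(|\xi|+|\xi'|)^{\frac r2-1}\sd(\xi,\xi'),
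\end{equation}
which yields \eqref{e.cont} for $\bar b$. This proves the theorem for $p\ge2$. For $p<2$ we return to $\bar a=\bar b^{-1}$ by Lemma~\ref{l.inv}, and we apply \eqref{e.equiv} to $b$ and to $\bar b$.\qed

\section{Concentration: Proof of Proposition~\ref{p.conc}}\label{sec:conc}

\subsection{Gaussian isoperimetry}

We realize $G$, together with the periodic fields defined below, on a space of continuous functions. The Cameron--Martin shifts of this Gaussian measure are those induced by $W\mapsto W+w$ with $w\in L^2(\R^d)^n$. Borell's inequality \cite{Borell} implies the following.
\begin{quote}
(B) If $\Pp[\cA]\ge\frac1{10}$ and $t\ge1$, then with probability at least $1-e^{-t}$ the sample is obtained from a sample in $\cA$ by a shift with $\|w\|_{L^2}\le3\sqrt t$.
\end{quote}
We may always remove a null set from $\cA$, so that partners enjoy all almost sure properties. We shall also use the following consequence of integrating tails. If $t_0\ge1$ and
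\begin{equation}\label{e.tail}
\Pp\big[|F-\med F|>Ct^CA\big]\le Ce^{-t}\ \text{ for all }t\ge t_0,\quad\text{then}\quad F-\E[F]=\cO(t_0^CA).
\end{equation}

\begin{lemma}[Averages of $Y$]\label{l.Y}
Let $(X,Y)$ have a stationary law, with $\E|Y|^{r'}\lesssim1$. Let $R,t_0\ge1$, and assume that $\sV(X,Y)$ is $(R,t,Ct^C)$-concentrated for all $t\ge t_0$. If $\psi$ is a vector field with $|\psi|\le R^{-d}\mathbf 1_{B_R}$, then $\int\psi\cdot(Y-\E[Y])=\cO(t_0^CR^{-d/2})$.
\end{lemma}

\begin{proof}
Let $F=\int\psi\cdot Y$ and $\cA=\{F\le\med F\}\cap\{\fint_{B_R}|Y|^{r'}\le C\}$. For $C$ large, $\Pp[\cA]\ge\frac14$. With $v=V_{r'}(Y)$ we have $Y=|v|^{\frac2{r'}-1}v$, and $1\le\frac2{r'}<2$. Hence
\[
|Y(\omega)-Y(\omega')|\lesssim|v(\omega')|^{\frac2{r'}-1}|v(\omega)-v(\omega')|+|v(\omega)-v(\omega')|^{\frac2{r'}} .
\]
If $\omega'\in\cA$ is a partner of $\omega$, H\"older's inequality gives $F(\omega)\le\med F+Ct^CR^{-d/2}$. We repeat this for $-F$ and use \eqref{e.tail}.
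\end{proof}

\subsection{The periodized problem}

Let $\square_L=(-\frac L2,\frac L2)^d$. For $L\ge4$ and $z\in\R^d$, set
\[
m^L:=\sum_{k\in\Z^d}m(\cdot+Lk),\qquad G^{L,z}(x):=\int_{z+\square_L}m^L(x-y)\,W(dy).
\]
This field is $L$-periodic, and its law is stationary and independent of $z$. The decay of $m$ gives
\begin{equation}\label{e.Gclose}
\E|G^{L,z}(x)-G(x)|^2\lesssim L^{-d}\qquad\text{for }x\in z+\square_{L/2}.
\end{equation}
For $|\xi|\le2$, let $(X^{L,z},Y^{L,z})$ be the periodic pair, of types $X$ and $Y$, with $Y^{L,z}=b(G^{L,z},X^{L,z})$ and $\fint_{\square_L}X^{L,z}=\xi$. Let $\sV^{L,z}=\sV(X^{L,z},Y^{L,z})$. In the next lemma we drop the superscripts.

\begin{lemma}\label{l.torus}
Let $\cM:=\sup_x\int_{B_1(x)}|X|^r$.
\begin{itemize}
\item[(a)] For every shift $w$, we have $\|\sV(W+w)-\sV(W)\|^2_{L^2(\square_L)}\le C\cM(W)\|w\|_{L^2}^2$.
\item[(b)] We have $\cM\le C\log^CL$ with probability at least $0.99$.
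\item[(c)] For $1\le\ell\le\frac L2$, we have $[Y]_\ell-\E[Y]=\cO(\ell^{-d/2}\log^CL)$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The two solutions have the same cell average of $X$. So the product of the differences of their $X$ and $Y$ components has zero integral over $\square_L$. Let $\delta G$ be the change in the coefficient field. By \eqref{e.pert},
\[
\|\sV(W+w)-\sV(W)\|^2_{L^2(\square_L)}\lesssim\int_{\square_L}|\delta G|^2|X(W)|^r\lesssim\cM(W)\int_{\square_L}\sup_{B_1(x)}|\delta G|^2\,dx .
\]
Since $x\mapsto\sup_{B_1(x)}|m|$ is integrable, Young's convolution inequality bounds the last integral by $C\|w\|_{L^2}^2$.

(b) The energy estimate gives $\cM\lesssim L^d$. Let $\cM_0$ be the smallest number such that $\Pp[\cM\le\cM_0]\ge0.99$. Fix $1\le R\le\frac L2$. For each $x$, stationarity and Markov's inequality show that
\[
\cA_x:=\{\cM\le\cM_0\}\cap\Big\{\int_{B_R(x)}|X|^r\le CR^d\Big\}
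\]
has probability at least $\frac14$. By (B) and (a), we have $\int_{B_R(x)}|X|^r\lesssim R^d+\cM_0t$ with probability at least $1-e^{-t}$.

Take $t=C\log L$ and a union bound over a grid of $CL^d$ points $x$. The hole-filling estimate \eqref{e.hole} then bounds $\cM$ with probability at least $0.99$. By the definition of $\cM_0$,
\[
\cM_0\le C_1R^{-\delta_0}(R^d+\cM_0\log L).
\]
Choose $R=(2C_1\log L)^{1/\delta_0}$ and absorb the last term. If this $R$ exceeds $\frac L2$, then $L\lesssim1$ and there is nothing to prove.

(c) By (B), (a) and (b), the field $\sV$ is $(\ell,t,Ct^C)$-concentrated for all $t\ge\log L$. Lemma~\ref{l.Y} applies.
\end{proof}

\subsection{Passage to the whole space}

\begin{lemma}\label{l.approx}
For $|\xi|\le2$ and $L\ge4$, we have $\Delta_L^2:=\fint_{\square_{L/8}}\E|\sV^{L,0}-\sV_\xi|^2\lesssim L^{-1/3}$.
\end{lemma}

\begin{proof}
\step1 Comparison of two correctors.

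Let $(X,Y)=(X^{L,0},Y^{L,0})$. Let $(X',Y')$ be either $(X_\xi,Y_\xi)$, or $(X^{2L,z},Y^{2L,z})$ with $|z|_\infty\le\frac L{16}$. Write $\sV$ and $\sV'$ for the corresponding fields. We claim that for $1\le\ell\le L$,
\begin{equation}\label{e.compare}
\fint_{\square_{L/8}}\E|\sV-\sV'|^2\lesssim\frac\ell L+\big\|[Y]_\ell-\E[Y]\big\|_{L^{r'}(\Omega)}+\big\|[Y']_\ell-\E[Y']\big\|_{L^{r'}(\Omega)} .
\end{equation}
Let $\chi$ be a cut-off for $\square_{L/8}$ in $\square_{L/4}$ with $|\nabla\chi|\lesssim L^{-1}$. By \eqref{e.pert}, \eqref{e.Gclose} and \eqref{e.meyersE},
\[
\E\int\chi|\sV-\sV'|^2\le C\,\E\int\chi\,(Y-Y')\cdot(X-X')+C .
\]
Each pair has a stationary law, so $X-\xi$, $X'-\xi$, $Y\cdot(X-\xi)$ and $Y'\cdot(X'-\xi)$ are centered. The expectation on the right therefore equals
\[
-\E\int\chi\,(Y-\E[Y])\cdot(X'-\xi)-\E\int\chi\,(Y'-\E[Y'])\cdot(X-\xi).
\]
In each integral we mollify both factors at scale $\ell$. By Lemma~\ref{l.divcurl} this costs at most $C\ell L^{d-1}$ in expectation. H\"older's inequality then gives \eqref{e.compare}.

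\step2 Summation over scales.

Take $\ell\sim\sqrt L$. When both pairs are periodic, Lemma~\ref{l.torus}(c) bounds the right-hand side of \eqref{e.compare} by $CL^{-1/3}$. When the second pair is the whole-space corrector, the mean ergodic theorem shows that $\Delta_L\to0$ as $L\to\infty$.

The cube $\square_{L/4}$ is, up to a null set, the disjoint union of the cubes $\square_{L/8}-z$ with $z\in\{\pm\frac L{16}\}^d$. Translating the white noise, we get
\[
\Delta_{2L}^2=2^{-d}\sum_z\fint_{\square_{L/8}}\E|\sV^{2L,z}-\sV_\xi|^2 .
\]
The triangle inequality now gives $\Delta_L\le\Delta_{2L}+CL^{-1/6}$. We sum this over $L,2L,4L,\dots$
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.conc}]
Choose $L\sim e^{Ct}$ with $C$ large, so that in particular $L\ge32R$. Average over $z\in\square_{L/16}$, translate the white noise, and use Lemma~\ref{l.approx}. This provides a deterministic $z$ such that
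\[
\sum_{\zeta\in\{\xi,\xi'\}}\E\int_{B_R}|\sV^{L,z}_\zeta-\sV_\zeta|^2\le CR^dL^{-\frac13}\le\tfrac1{100}e^{-t}.
\]
Let $\cA_1$ be the event on which both integrals are at most $1$. Then $\Pp[\cA_1^c]\le\frac1{100}e^{-t}$. Let $\cA_2$ be the event on which the bound of Lemma~\ref{l.torus}(b) holds for both slopes.

If $\Pp[\cA]\ge\frac14$, then $\Pp[\cA\cap\cA_1\cap\cA_2]\ge\frac1{10}$. By (B), with probability at least $1-2e^{-t}$ the sample $\omega$ lies in $\cA_1$ and is a shift, of norm at most $3\sqrt t$, of some $\omega'\in\cA\cap\cA_1\cap\cA_2$. For both slopes, Lemma~\ref{l.torus}(a) gives
\[
\|\sV_\zeta(\omega)-\sV_\zeta(\omega')\|_{L^2(B_R)}\le2+C\sqrt t\,\log^CL\le Ct^C .\qedhere
\]
\end{proof}

\begin{corollary}\label{c.easy}
For $|\xi|,|\xi'|\le2$, $R\ge1$ and $|\psi|\le R^{-d}\mathbf 1_{B_R}$,
\begin{align}
\int_{B_1}|X_\xi|^r&=\cO(1),\label{e.E1}\\
\fint_{B_R}|\sV_\xi-\sV_{\xi'}|^2&=\cO\big(|\xi-\xi'|^2+R^{-d}\log^C(2+R)\big),\label{e.E2}\\
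\int\psi\cdot(Y_\xi-\bar b(\xi))&=\cO\big(R^{-\frac d2}\log^C(2+R)\big).\label{e.E3}
\end{align}
\end{corollary}

\begin{proof}
For \eqref{e.E1} and \eqref{e.E2}, let $\cA$ be the event on which the left-hand side is at most twice its expectation. This expectation is bounded by $C$ in the first case, and by $C|\xi-\xi'|^2$ in the second by Theorem~\ref{th.struct}. Apply Proposition~\ref{p.conc} and the triangle inequality in $L^2$. The bound \eqref{e.E3} follows from Lemma~\ref{l.Y}.
\end{proof}

\section{Coercivity in the large: Proof of Proposition~\ref{p.coer}}\label{sec:coer}

We write $X=X_\xi$ and $Y=Y_\xi$, and we may assume $\kappa<1$.

\step1 The test fields and the good event.

Let $c_0>0$ be small. For dyadic $h\in[L^{-d/2},c_0]$ and $e\in\{\pm e_1,\dots,\pm e_d\}$, let $\xi'$ solve $\bar b(\xi')=\bar b(\xi)+he$. By Theorem~\ref{th.struct}, $|\xi'-\xi|\lesssim h$, and in particular $|\xi'|\le2$. Set
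\[
J:=Y_{\xi'}-Y-he,\qquad\mathsf e:=|V(X_{\xi'})-V(X)|^2 .
\]
The field $J$ is centered and of type $Y$.

Let $\cK\ge1$ be the smallest number such that, for all such $h$ and $e$, all $1\le\ell'\le\ell\le L$, and all $x\in B_{20L}$,
\begin{equation}\label{e.K}
\int_{B_1(x)}(|X|^r+|X_{\xi'}|^r)\le\cK,\qquad\fint_{B_{3\ell}(x)}\mathsf e\le\cK(h^2+\ell^{-d}),\qquad\fint_{B_{2\ell}(x)}|[J]_{\ell'}|^2\le\cK\ell'^{-d}.
\end{equation}
After enlarging the balls, it suffices to check these conditions for $x$ in a grid. This leaves at most $CL^C$ conditions. Corollary~\ref{c.easy}, Minkowski's inequality and a union bound give $\cK=\cO(\log^C(2+L))$. We define
\[
\cG:=\big\{\cK\le C_2L^{\frac{\kappa^2}{d+\kappa}}\big\},
\]
with $C_2$ so large that $\Pp[\cG^c]\le\frac14L^{-d}$. The rest of the proof is deterministic.

Assume $h\ge\ell^{-d/2}$, let $x\in B_{10L}$, and let $1\le\ell'\le\ell$. By \eqref{e.dY}, H\"older's inequality and \eqref{e.K}, we have $|[Y_{\xi'}-Y]_{\ell'}(y)|^2\lesssim\cK\fint_{B_{\ell'}(y)}\mathsf e$ for $y\in B_{2\ell}(x)$. In the same way we bound $Y_{\xi'}-Y$ in $L^{r'}$. Together with \eqref{e.K}, this gives
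\begin{equation}\label{e.J}
\Big(\fint_{B_{2\ell}(x)}|J|^{r'}\Big)^{\frac1{r'}}\lesssim\cK h,\qquad
\Big(\fint_{B_{2\ell}(x)}|[J]_{\ell'}|^2\Big)^{\frac12}\lesssim\cK\min\{h,\ell'^{-\frac d2}\}.
\end{equation}

\step2 A pointwise recursion.

Set $R_\ell:=10L-8\ell$ and $s_\ell(x)^2:=\fint_{B_{2\ell}(x)}\Phi_X(Z)$. We claim that for every $\Theta\ge1$, every $2\le\ell\le L$ and every $x\in B_{R_\ell}$,
\begin{multline}\label{e.rec}
|[Z]_\ell(x)|\lesssim\cK\Big(s_\ell(x)+\Theta\ell^{-\frac d2}+\ell^{-1}s_\ell(x)^{\frac2r}\Big)\\
+\cK\sum_{1\le\ell'<\ell}\frac{\ell'}\ell\min\Big\{1,\frac{(\ell/\ell')^{d/2}}\Theta\Big\}\Big(\fint_{B_{2\ell}(x)}|[Z]_{\ell'}|^2\Big)^{\frac12}.
\end{multline}
Let $H:=s_\ell(x)+\Theta\ell^{-d/2}$. If $2H>c_0$, then $|[Z]_\ell(x)|\lesssim s_\ell(x)^{2/r}\lesssim H$, and \eqref{e.rec} holds. Otherwise choose a dyadic $h\in[H,2H)$, and choose $e$ such that $|[Z]_\ell(x)|\lesssim e\cdot[Z]_\ell(x)$. With $\chi=\rho_\ell(x-\cdot)$ we have
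\[
h\,e\cdot[Z]_\ell(x)=\int\chi\,(Y_{\xi'}-Y)\cdot Z-\int\chi\,J\cdot Z .
\]
By \eqref{e.young} and \eqref{e.K}, the first integral is at most $C(\cK h^2+s_\ell(x)^2)\lesssim\cK h^2$. We split the second into
\[
\int\chi\big(J\cdot Z-[J]_1\cdot[Z]_1\big)+\sum_{1\le\ell'\le\ell/4}\int\chi\big([J]_{\ell'}\cdot[Z]_{\ell'}-[J]_{2\ell'}\cdot[Z]_{2\ell'}\big)+\int\chi\,[J]_{\ell/2}\cdot[Z]_{\ell/2}.
\]
Recall that $[F]_{2\ell'}=\varphi_{2\ell'}*[F]_{\ell'}$ and $|\nabla\chi|\lesssim\ell^{-d-1}$. We apply Lemma~\ref{l.divcurl} with exponents $(r,r')$ to the first term, and with exponents $(2,2)$ to the terms of the sum. To the last term we apply the Cauchy--Schwarz inequality. By \eqref{e.J},
\[
\Big|\int\chi\,J\cdot Z\Big|\lesssim\frac{\cK h}\ell s_\ell(x)^{\frac2r}+\cK\sum_{1\le\ell'<\ell}\frac{\ell'}\ell\min\{h,\ell'^{-\frac d2}\}\Big(\fint_{B_{2\ell}(x)}|[Z]_{\ell'}|^2\Big)^{\frac12}.
\]
Dividing by $h\ge\Theta\ell^{-d/2}$ gives \eqref{e.rec}.

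\step3 Solving the recursion.

For $1\le\ell\le L$, set
\[
\mathsf n(\ell):=\ell\,\Big(L^{-d}\int_{B_{R_\ell}}|[Z]_\ell|^2\Big)^{\frac12}.
\]
We claim that
\begin{equation}\label{e.n}
\mathsf n(\ell)\lesssim\cK^{1+\frac d\kappa}\,\ell^\kappa(\ell s+s^\gamma).
\end{equation}
Since $|Z|^r\le\Phi_X(Z)$, we always have $\mathsf n(\ell)\lesssim\ell s^{2/r}$. This proves \eqref{e.n} if $s=0$ or $s\ge1$.

Let $0<s<1$ and $\ell_0:=s^{-\frac4{rd}}>1$. This threshold is chosen so that
\[
\ell_0s^{\frac2r}=\ell_0^{1-\frac d2}=s^\gamma .
\]
For $\ell\le\ell_0$ we thus have $\mathsf n(\ell)\lesssim s^\gamma$. For $\ell>\ell_0$ we take the $L^2(B_{R_\ell})$ norm of \eqref{e.rec}. We use Jensen's inequality for $s_\ell^{2/r}$, the inequality $R_\ell+2\ell\le R_{\ell'}$ for $\ell'<\ell$, and the bounds $\ell^{1-d/2}\le s^\gamma$ and $s^{2/r}\le s^\gamma$. We also use $\min\{1,y\}\le y^{\kappa/d}$. The result is
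\[
\mathsf n(\ell)\le C\cK\Theta(\ell s+s^\gamma)+C\cK\Theta^{-\frac\kappa d}\sum_{1\le\ell'<\ell}\Big(\frac\ell{\ell'}\Big)^{\frac\kappa2}\mathsf n(\ell').
\]
Let $\mathsf n^*$ be the maximum of $\mathsf n(\ell)/(\ell^\kappa(\ell s+s^\gamma))$ over $1\le\ell\le L$. Since $\sum_{\ell'<\ell}(\ell'/\ell)^{\kappa/2}\lesssim1$, we obtain
\[
\mathsf n^*\le C\cK\Theta+C_3\cK\Theta^{-\frac\kappa d}\mathsf n^* .
\]
The choice $\Theta=(2C_3\cK)^{d/\kappa}$ proves \eqref{e.n}.

\step4 Conclusion.

Extend $\Xi$ by zero and write
\[
\int\Xi\cdot Z=\int(\Xi-[\Xi]_1)\cdot Z+\sum_{1\le\ell<L}\int(\Xi-\varphi_{2\ell}*\Xi)\cdot[Z]_\ell+\int\Xi\cdot[Z]_L .
\]
All integrands are supported in $B_{2L}\subset B_{R_\ell}$. We have $\|\Xi-\varphi_{2\ell}*\Xi\|_{L^2}\lesssim\ell\|\nabla\Xi\|_{L^2}$ and $\|\Xi\|_{L^2}\lesssim L\|\nabla\Xi\|_{L^2}$. Hence
\[
\Big|\fint_{B_L}\Xi\cdot Z\Big|\lesssim\Big(\fint_{B_L}|\nabla\Xi|^2\Big)^{\frac12}\Big(s^{\frac2r}+\sum_{1\le\ell\le L}\mathsf n(\ell)\Big).
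\]
On $\cG$ we have $\cK^{1+d/\kappa}\lesssim L^\kappa$, and moreover $s^{2/r}\le s+s^\gamma$. So \eqref{e.n} gives \eqref{e.coer} with $2\kappa$ in place of $\kappa$.\qed

\section{Control of correctors: Proof of Theorem~\ref{th.corr}}\label{sec:corr}

By homogeneity we may normalize $|\E[X]|=1$. Part (i) is \eqref{e.E1}, and the statement of (ii) for $Y$ is \eqref{e.E3}.

\step1 Averages of $X$.

Let $F$ be a component of $\int\psi_RX_\xi$, and let $R\le L<2R$. The event $\cA=\cG\cap\{F\le\med F\}$ has probability at least $\frac14$. Let $t\ge\log(2+10L)$. By Proposition~\ref{p.conc}, with probability at least $1-2e^{-t}$ the sample $\omega$ has a partner $\omega'\in\cA$ on $B_{10L}$. The field $Z=X_\xi(\omega)-X_\xi(\omega')$ is of type $X$, and
\[
s^2=\fint_{B_{10L}}\Phi_{X_\xi(\omega')}(Z)\lesssim t^CL^{-d}.
\]
We apply \eqref{e.coer} in the sample $\omega'$, with $\Xi$ equal to $L^d\psi_R$ times a basis vector. Since $|\nabla\Xi|\lesssim L^{-1}$,
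\[
F(\omega)-\med F\lesssim L^\kappa(s+L^{-1}s^\gamma)\lesssim t^CL^\kappa\big(L^{-\frac d2}+L^{-1-\frac{\gamma d}2}\big)\lesssim t^CL^{\kappa-\beta},
\]
because $1+\frac{\gamma d}2=\beta\le\frac d2$. The same bound holds for $-F$. Since $\kappa$ is arbitrary, \eqref{e.tail} gives (ii).

\step2 Growth of the potentials.

Let $F$ be $\nabla\phi_\xi$ or $q_\xi-\bar a(\xi)$. By (ii), for $\ell\ge1$ and at every point,
\begin{equation}\label{e.avg}
|[F]_\ell|+\ell|\nabla[F]_\ell|=\cO(\ell^{-\beta+\kappa}).
\end{equation}
Consider the truncated potentials $\Pi^L[F]$ of \eqref{e.Pi}, which satisfy $\cD\Pi^L[F]=F-[F]_L$. Their first term $K_0\circledast F$ is controlled on unit balls by (i) and Young's inequality. By \eqref{e.avg}, the term $K_{2\ell}\circledast[F]_\ell$ is $\cO(\ell^{1-\beta+\kappa})$ and its gradient is $\cO(\ell^{-\beta+\kappa})$.

If $d\ge3$, then $\beta>1$, and we take $\kappa<\beta-1$. The series converges as $L\to\infty$. Its sum is a stationary choice of $\phi_\xi$, respectively $\sigma_\xi$, and it satisfies the stated bound.

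If $d=2$, then $\beta=1$, and we subtract from each term its average over $B_1$. On $B_1(x)$, the term of scale $\ell$ is then $\cO(\min\{\ell,1+|x|\}\ell^{-1+\kappa})$. These terms sum to $\cO((1+|x|)^\kappa)$.\qed

\section{Quantitative two-scale expansion: Proof of Theorem~\ref{th.2s}}\label{sec:2s}

We rescale the problem to $U_\e:=\e^{-1}U$. Let $(\tilde X,\tilde Y)$ be the pair formed by $(\nabla u_\e)(\e\cdot)$ and its flux, and let $(\bar X,\bar Y)$ be the corresponding pair for $\bar u$. Thus $\tilde Y=b(G,\tilde X)$ and $\bar Y=\bar b(\bar X)$. Set $\bar V:=V(\bar X)$.

By Theorem~\ref{th.struct} and \eqref{e.equiv}, $\bar V$ is a bi-Lipschitz function of $V_p(\nabla\bar u)(\e\cdot)$, and
\begin{equation}\label{e.err}
\mathcal E_\e\sim\e^d\,\E\int_{U_\e}\big|V(\tilde X(x))-V(X_{\bar X(x)}(x))\big|^2dx .
\end{equation}
We shall use the exponents
\[
\nu:=\tfrac2r\big(1-\tfrac1\beta\big)\le\gamma,\qquad\beta_0:=\tfrac1{1-\nu}\in[1,\beta].
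\]
Note that $\beta_0>1$ exactly when $d\ge3$. The exponent $\kappa>0$ is taken small.

\step1 Construction of the expansion.

Let $\delta(x)$ be the distance from $x$ to $\partial U_\e$, and let $L_*\ge1$ be a scale to be chosen. A Whitney covering provides finitely many balls $B^j$ ($j\ge1$), with dyadic radii $L_j\in[1,L_*]$, and functions $0\le\eta_j\in C_c^\infty(B^j)$ with the following properties.
\begin{itemize}
\item The balls $20B^j$ lie in $U_\e$ and have bounded overlap. On $20B^j$ we have $L_j\sim\min\{L_*,\delta\}$.
\item If $B^k$ meets $10B^j$, then $L_k/L_j\in\{\frac12,1,2\}$, and so $B^k\subset20B^j$. We call such $k$ \emph{neighbors} of $j$.
\item We have $L_j|\nabla\eta_j|+L_j^2|\nabla^2\eta_j|\lesssim1$. The function $\eta_0:=1-\sum_{j\ge1}\eta_j$ is non-negative and vanishes on $\{\delta\ge C\}$.
\end{itemize}
Define $\xi_j$ by $V(\xi_j)=\fint_{B^j}\bar V$, and set $h_j^2:=L_j^2\fint_{20B^j}|\nabla\bar V|^2$. By Poincar\'e's inequality, for every neighbor $k$ of $j$,
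\begin{equation}\label{e.osc}
\fint_{20B^j}|\bar V-V(\xi_j)|^2+|V(\xi_k)-V(\xi_j)|^2\lesssim h_j^2 .
\end{equation}
Write $X_j=X_{\xi_j}$, $Y_j=Y_{\xi_j}$, $I_j=X_j-\xi_j$ and $J_j=Y_j-\bar b(\xi_j)$. With the potentials \eqref{e.Pi}, define
\[
X^{2s}:=\bar X+\sum_k\cD\big(\eta_k\Pi^{L_k}[I_k]\big),\qquad Y^{2s}:=\bar Y+\sum_k\cD\big(\eta_k\Pi^{L_k}[J_k]\big).
\]
Here and below, sums run over $k\ge1$. Expanding the derivatives gives
\[
X^{2s}=\eta_0\bar X+\sum_k\eta_kX_k+S,\qquad Y^{2s}=\eta_0\bar Y+\sum_k\eta_kY_k+T,
\]
where
\begin{align*}
S&:=\sum_k\Big(\eta_k(\bar X-\xi_k)-\eta_k[I_k]_{L_k}+\Pi^{L_k}[I_k]\nabla\eta_k\Big),\\
T&:=\sum_k\Big(\eta_k(\bar Y-\bar b(\xi_k))-\eta_k[J_k]_{L_k}+\Pi^{L_k}[J_k]\nabla\eta_k\Big).
\end{align*}

Let $Z:=\tilde X-X^{2s}$ and $D:=\Phi_{X^{2s}}(Z)$. One of the two fields $Z$ and $\tilde Y-Y^{2s}$ is the gradient of a function in $W_0^{1,p}(U_\e)$, and the other is divergence-free. So $Z$ is of type $X$, and the two fields are orthogonal. By \eqref{e.equiv},
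\begin{multline}\label{e.energy}
c\int D\le\int\big(Y^{2s}-b(G,X^{2s})\big)\cdot Z\\
=\sum_j\int\eta_j\big(Y_j-b(G,X^{2s})\big)\cdot Z+\sum_j\int\eta_jT\cdot Z+\int\eta_0\big(\bar Y-b(G,X^{2s})+T\big)\cdot Z .
\end{multline}

\step2 The local estimates, and their proof in the easy cases.

Set
\[
\mu_j:=|V(X^{2s})-V(X_j)|^2,\qquad E_j:=L_j^{C\kappa}\big(h_j^2+|\xi_j|^rL_j^{-2\beta_0}\big),
\]
where the constant in the exponent depends only on $r$. We claim that for all $j$ and all $0<\theta\le1$,
\begin{align}
\E\fint_{10B^j}\mu_j&\lesssim E_j,\label{e.A}\\
\E\fint_{B^j}\eta_jT\cdot Z&\le\theta\,\E\fint_{10B^j}\Phi_{X_j}(Z)+C_\theta E_j .\label{e.B}
\end{align}
For stationary $F$ we have $\|\Pi^L[F]\|_{L^q(\Omega)}\lesssim L\|F\|_{L^q(\Omega)}$. Hence, at every $x\in U_\e$,
\begin{equation}\label{e.triv}
\E\big[|X^{2s}|^r+|T|^{r'}\big](x)\lesssim|\bar X(x)|^r+\sum_{k:\,x\in B^k}|\xi_k|^r .
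\end{equation}
Call $j$ \emph{regular} if $\eta_0=0$ on $10B^j$ and $h_j^2<c_1|\xi_j|^r$, for a small constant $c_1$. If $j$ is not regular, then $L_j\lesssim1$ or $|\xi_j|^r\lesssim h_j^2$. In both cases $h_j^2+|\xi_j|^r\lesssim E_j$. Then \eqref{e.A} and \eqref{e.B} follow from \eqref{e.triv}, \eqref{e.osc}, and the inequality $|T||Z|\le\theta|Z|^r+C_\theta|T|^{r'}$.

In Steps 3 and 4, $j$ is regular. By homogeneity we assume $|\xi_j|=1$. We write
\[
L=L_j,\qquad h=h_j,\qquad H:=h+L^{-\beta_0},\qquad\text{so that}\quad H\le2,\quad L^{-1}\le H^{1-\nu}.
\]
Neighbors satisfy $|\xi_k-\xi_j|\lesssim h$ and $\frac12\le|\xi_k|\le2$. On $10B^j$ we have $\sum_k\eta_k=1$ and $\sum_k\nabla\eta_k=0$.

\step3 Proof of \eqref{e.A}.

On $10B^j$ we have $X^{2s}-X_j=\sum_k\eta_k(X_k-X_j)+(\bar X-\xi_j)+S'$, where
\[
S':=\sum_k\Big(\eta_k(\xi_j-\xi_k)-\eta_k[I_k]_{L_k}+\big(\Pi^L[I_k-I_j]+(\Pi^{L_k}-\Pi^L)[I_k]\big)\nabla\eta_k\Big).
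\]
Theorem~\ref{th.struct} gives $\E\,\Phi_{X_j}(X_k-X_j)\lesssim h^2$. Since $\bar X$ is deterministic and $\E|X_j|^{r-2}\lesssim1$, we also have $\E\,\Phi_{X_j}(\bar X-\xi_j)\lesssim|\bar V-V(\xi_j)|^2$. The average of this quantity is controlled by \eqref{e.osc}.

It remains to bound $S'$. We have $\|I_k-I_j\|_{L^r(\Omega)}\lesssim h^{2/r}$. Interpolating with \eqref{e.avg} gives
\[
\|[I_k-I_j]_\ell\|_{L^r(\Omega)}\lesssim\min\{h^{\frac2r},\ell^{-\beta+\kappa}\}\le\ell^{\kappa-1}h^\nu,\qquad\text{hence}\qquad\|\Pi^L[I_k-I_j]\|_{L^r(\Omega)}\lesssim L^\kappa h^\nu .
\]
The difference $(\Pi^{L_k}-\Pi^L)[I_k]$ consists of at most one term of \eqref{e.Pi}, at a scale comparable to $L$. By \eqref{e.avg} its norm is at most $CL^{1-\beta+\kappa}$. Altogether,
\[
\|S'(x)\|_{L^r(\Omega)}\lesssim h+L^{\kappa-\beta}+L^{\kappa-1}h^\nu\lesssim L^\kappa H .
\]
By H\"older's inequality, $\E\,\Phi_{X_j}(S')\lesssim L^{r\kappa}H^2$. This proves \eqref{e.A}.

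\step4 Proof of \eqref{e.B}.

Let $\pi$ be the radial retraction of $\R^d$ onto the closed ball of radius $2$. On $B^j$ we split $T=T'+T''$, where
\begin{align*}
T''&:=\bar b(\bar X)-\bar b(\pi\bar X)+\sum_k\big(K_0\circledast(J_k-J_j)\big)\nabla\eta_k,\\
T'&:=\bar b(\pi\bar X)-\bar b(\xi_j)+\sum_k\Big(\eta_k(\bar b(\xi_j)-\bar b(\xi_k))-\eta_k[J_k]_{L_k}+\tau_k\nabla\eta_k\Big),\\
\tau_k&:=\sum_{1\le\ell<L}K_{2\ell}\circledast[J_k-J_j]_\ell+(\Pi^{L_k}-\Pi^L)[J_k].
\end{align*}

\smallskip\noindent\emph{The rough part.} We have
\[
|\bar b(\bar X)-\bar b(\pi\bar X)|^{r'}\lesssim|\bar X|^r\mathbf 1_{|\bar X|>2}\lesssim|\bar V-V(\xi_j)|^2,
\]
and $\|J_k-J_j\|_{L^{r'}(\Omega)}\lesssim h$ by \eqref{e.Ydiff}. Since $r'(2-\nu)\ge r'(2-\frac2r)=2$,
\[
\E\fint_{B^j}|T''|^{r'}\lesssim h^2+(h/L)^{r'}\lesssim h^2+H^{r'(2-\nu)}\lesssim H^2 .
\]
By Young's inequality, the contribution of $T''$ satisfies \eqref{e.B}.

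\smallskip\noindent\emph{The smooth part.} We first show that
\begin{equation}\label{e.N}
\E[\cN^2]\lesssim L^{4\kappa}H^2,\qquad\cN^2:=\fint_{B^j}\big(|T'|^2+L^2|\nabla T'|^2\big).
\end{equation}
By Theorem~\ref{th.struct}, $\bar b(\pi\bar X)$ is a Lipschitz function of $\bar V$. So the deterministic terms of $T'$ contribute at most $Ch^2$. By \eqref{e.E3}, the fields $[J_k]_\ell$ and $\ell\nabla[J_k]_\ell$ are $\cO(L^{\kappa-d/2})=\cO(L^\kappa H)$ when $\ell\sim L$. This takes care of $\eta_k[J_k]_{L_k}$ and of the last term of $\tau_k$.

For the sum in $\tau_k$, let $A:=1+\int_{B_1}(|X_k|^r+|X_j|^r)$, which is $\cO(1)$ by \eqref{e.E1}. By \eqref{e.dY},
\[
|[Y_k-Y_j]_{1/2}(0)|^2\lesssim A\int_{B_1}|V(X_k)-V(X_j)|^2\lesssim A^2 .
\]
We use the first bound on $\{A\le L^\kappa\}$ and the second on its complement. This gives $\E|[J_k-J_j]_{1/2}|^2\lesssim L^\kappa h^2+L^{-d}\lesssim L^\kappa H^2$. Since $[F]_\ell=\varphi_\ell*[F]_{\ell/2}$, it follows that for all $\ell\ge1$,
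\[
\|[J_k-J_j]_\ell\|_{L^2(\Omega)}+\ell\|\nabla[J_k-J_j]_\ell\|_{L^2(\Omega)}\lesssim L^\kappa H .
\]
Summing over $\ell<L$ gives $L^{-1}\|\tau_k\|_{L^2(\Omega)}+\|\nabla\tau_k\|_{L^2(\Omega)}\lesssim L^{2\kappa}H$, and \eqref{e.N} follows.

Let now $\cG$ be the event of Proposition~\ref{p.coer} for the slope $\xi_j$, translated to the ball $B^j$. Let $s^2=\fint_{10B^j}\Phi_{X_j}(Z)$. Since $\nu\le\gamma\le1$,
\[
L^{-1}s^\gamma\le s+H^{1-\nu}s^\nu\lesssim s+H .
\]
On $\cG$ we apply \eqref{e.coer} with $\Xi=\eta_jT'$ and obtain
\[
\fint_{B^j}\eta_jT'\cdot Z\le CL^\kappa\cN(s+H)\le\theta s^2+C_\theta L^{2\kappa}\cN^2+H^2 .
\]
On $\cG^c$, Young's inequality and $|T'|^{r'}\le1+|T'|^2$ give the bound $\theta s^2+C_\theta(1+\cN^2)$. Since $\Pp[\cG^c]\le L^{-d}\le H^2$, the estimate \eqref{e.B} follows from \eqref{e.N}.

\step5 Proof of \eqref{e.2s}.

We estimate the three terms in \eqref{e.energy}. By \eqref{e.young}, the integrand of the first is at most $\eta_j(\theta D+C_\theta\mu_j)$. For the second we use \eqref{e.B} and the bound $\Phi_{X_j}(Z)\lesssim D+\mu_j$ from \eqref{e.young}. For the third we use Young's inequality and \eqref{e.triv}, noting that a ball $B^k$ that meets $\{\eta_0>0\}$ is not regular. We insert \eqref{e.A}, use the bounded overlap, and take $\theta$ small. This gives
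\begin{equation}\label{e.sum}
\E\int_{U_\e}D\lesssim\sum_j|B^j|E_j+\int_{\{\delta\le C\}}|\bar V|^2 .
\end{equation}
On $B^j$, the integrand in \eqref{e.err} is at most $C(D+\mu_j+|V(X_j)-V(X_{\bar X})|^2)$. By Theorem~\ref{th.struct}, the expectation of the last term is at most $C|\bar V-V(\xi_j)|^2$. Outside the balls we have $X^{2s}=\bar X$ and $\delta\le C$, and the expectation of the integrand is at most $C(\E[D]+|\bar V|^2)$. So $\e^{-d}\mathcal E_\e$ is also bounded by the right-hand side of \eqref{e.sum}. Since $|\xi_j|^r\le\fint_{B^j}|\bar V|^2$,
\[
\e^{-d}\mathcal E_\e\lesssim L_*^{2+C\kappa}\int_{U_\e}|\nabla\bar V|^2+\int_{U_\e}|\bar V|^2\min\{L_*,1+\delta\}^{-2\beta_0+C\kappa}.
\]
In a Lipschitz domain, $\int_{\{x\in U:\,\mathrm{dist}(x,\partial U)<t\}}|v|^2\lesssim t\|v\|_{H^1(U)}^2$ for all $t>0$. We decompose $U_\e$ into dyadic layers and use $2\beta_0-C\kappa>1$. This yields
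\[
\mathcal E_\e\lesssim\Big(\e+L_*^{C\kappa}\big(\e^2L_*^2+L_*^{-2\beta_0}\big)\Big)\|V_p(\nabla\bar u)\|_{H^1(U)}^2 .
\]
For $L_*\sim\e^{-1/(1+\beta_0)}$, the prefactor is at most $C(\e+\e^{\frac{2\beta_0}{1+\beta_0}-C\kappa})$. If $d\ge3$, then $\beta_0>1$, and this is at most $C\e$ for small $\kappa$. If $d=2$, then $\beta_0=1$, and it is at most $C\e^{1-C\kappa}$. This proves \eqref{e.2s}.

\step6 The lower bound.

In this step $\xi$ is again the mean gradient, and $\bar u=\xi\cdot x$. After relabelling the coordinates, $\partial_1\phi_\xi\not\equiv0$. The function $v:=\e^{-1}u_\e(\e\cdot)-\xi\cdot x-\phi_\xi$ has trace $-\phi_\xi$ on the face $\{x_d=0\}$ of $U_\e$. Let $Q\subset U_\e$ be a unit cube with one face $\Sigma$ in this plane. By the trace and Poincar\'e inequalities,
\[
\E\int_Q|\nabla v|^p\gtrsim c_2:=\E\Big[\inf_{t\in\R}\int_\Sigma|\phi_\xi-t|^p\Big].
\]
By stationarity, $c_2$ does not depend on $Q$. It is positive, for otherwise $\phi_\xi$ would be constant on almost every plane $\{x_d=t\}$.

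Let $\tilde D:=|V_p(\xi+\nabla\phi_\xi+\nabla v)-V_p(\xi+\nabla\phi_\xi)|^2$. By \eqref{e.V}, we have $|\nabla v|^p\lesssim\tilde D$ if $p\ge2$, and
\[
|\nabla v|^p\lesssim\tilde D+\tilde D^{\frac p2}|\xi+\nabla\phi_\xi|^{p(1-\frac p2)}\qquad\text{if }p<2 .
\]
In both cases, H\"older's inequality shows that $\E\int_Q\tilde D$ is bounded below, independently of $Q$ and $\e$. There are $\lfloor\e^{-1}\rfloor^{d-1}$ disjoint such cubes, so $\mathcal E_\e\ge c\,\e$.\qed

\appendix

\section{Deterministic estimates}\label{app}

\subsection{Pointwise inequalities}

We start from the classical equivalence, valid for $1<s<\infty$,
\begin{equation}\label{e.V}
|V_s(P)-V_s(P')|^2\sim(|P|+|P'|)^{s-2}|P-P'|^2 .
\end{equation}
For this and for inequalities of the type \eqref{e.young}, see \cite{DE}.

\begin{lemma}\label{l.inv}
If $a$ satisfies Hypothesis~\ref{h.op} with exponent $p$, then $a(g,\cdot)^{-1}$ satisfies it with exponent $p'$ and another constant.
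\end{lemma}

\begin{proof}
The map $a(g,\cdot)$ is continuous, strictly monotone and coercive, hence bijective. Let $Q=a(g,P)$ and $Q'=a(g,P')$. Then $|Q|\sim|P|^{p-1}$, and
\[
|Q-Q'|\sim(|P|+|P'|)^{p-2}|P-P'|,\qquad(Q-Q')\cdot(P-P')\sim|Q-Q'||P-P'| .
\]
Since $\frac{2-p}{p-1}=p'-2$, this gives \eqref{e.mon} and \eqref{e.cont} for the inverse. If $a(g,P)=a(g',P')$, then $|P|\sim|P'|$ and $|a(g,P)-a(g,P')|\lesssim|g-g'||P'|^{p-1}$. Hence $|P-P'|\lesssim|g-g'||P|$, which is \eqref{e.lip} for the inverse.
\end{proof}

\begin{lemma}\label{l.point}
Let $b$ satisfy Hypothesis~\ref{h.op} with exponent $r\ge2$. Let $Y=b(g,X)$, $Y'=b(g,X')$ and $\mathsf e=|V(X)-V(X')|^2$. Then, for all $Z\in\R^d$ and $0<\theta\le1$,
\begin{gather}
\mathsf e\sim\Phi_X(X'-X)\sim(Y-Y')\cdot(X-X')\sim|V_{r'}(Y)-V_{r'}(Y')|^2,\label{e.equiv}\\
|Y-Y'|\lesssim\mathsf e^{\frac12}(|X|+|X'|)^{\frac r2-1},\label{e.dY}\\
|Y-Y'||Z|\le\theta\Phi_X(Z)+C_\theta\mathsf e,\qquad\Phi_{X'}(Z)\lesssim\Phi_X(Z)+\mathsf e .\label{e.young}
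\end{gather}
If moreover $|Y''-Y'|\le\vartheta|X'|^{r-1}$ for some $\vartheta\ge0$, then
\begin{equation}\label{e.pert}
|\sV(X,Y)-\sV(X',Y'')|^2\le C(Y-Y'')\cdot(X-X')+C\vartheta^2|X'|^r .
\end{equation}
\end{lemma}

\begin{proof}
The bounds \eqref{e.equiv} and \eqref{e.dY} follow from \eqref{e.V}, \eqref{e.mon}, \eqref{e.cont} and $|Y|\sim|X|^{r-1}$. For \eqref{e.young}, apply Young's inequality to
\[
|Y-Y'|\lesssim|X|^{r-2}|X-X'|+|X-X'|^{r-1}\quad\text{and}\quad|X'|^{r-2}\lesssim|X|^{r-2}+|X-X'|^{r-2}.
\]
For \eqref{e.pert}, note that
\[
(Y-Y'')\cdot(X-X')\ge c\,\mathsf e-C\vartheta|X'|^{\frac r2}\mathsf e^{\frac12},
\]
and that, since $r'\le2$, we have $|V_{r'}(Y'')-V_{r'}(Y')|^2\lesssim|Y'|^{r'-2}|Y''-Y'|^2\lesssim\vartheta^2|X'|^r$.
\end{proof}

\subsection{Meyers' estimate and hole-filling}

Let $u$ solve $\nabla\cdot a(g(x),\nabla u)=0$ in $B_{2R}$, with $g$ measurable. Then $|X|^r\sim|\nabla u|^p$. By \cite[Chapter~6]{Giusti}, there is $\delta_1>0$ depending on $d,p,\Lambda$ such that
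\[
\Big(\fint_{B_R}|X|^{r(1+\delta_1)}\Big)^{\frac1{1+\delta_1}}\lesssim\fint_{B_{2R}}|X|^r .
\]
With $\delta_0=\frac{d\delta_1}{1+\delta_1}$, H\"older's inequality shows that solutions in $B_R(x)$ with $R\ge1$ satisfy
\begin{equation}\label{e.hole}
\int_{B_1(x)}|X|^r\lesssim R^{-\delta_0}\int_{B_R(x)}|X|^r .
\end{equation}
For whole-space correctors we let $R\to\infty$ in Meyers' estimate and use the ergodic theorem. For periodized correctors we take $R\sim L$ and use stationarity. In both cases,
\begin{equation}\label{e.meyersE}
\E|X|^{r(1+\delta_1)}\lesssim|\xi|^{r(1+\delta_1)} .
\end{equation}

\subsection{Mollifiers, potentials, and a div-curl estimate}

Let $\varphi$ be a smooth radial probability density supported in $B_{1/2}$, and let $\varphi_\ell=\ell^{-d}\varphi(\frac\cdot\ell)$. The infinite convolution $\rho_\ell:=\varphi_\ell*\varphi_{\ell/2}*\varphi_{\ell/4}*\cdots$ is a smooth radial probability density supported in $\overline B_\ell$. It satisfies $\rho_\ell=\ell^{-d}\rho_1(\frac\cdot\ell)$ and $\rho_{2\ell}=\varphi_{2\ell}*\rho_\ell$.

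Let $\Gamma$ be the fundamental solution of the Laplacian, and set
\[
K_0:=\nabla(\Gamma-\rho_1*\Gamma),\qquad K_\ell:=\nabla(\Gamma-\varphi_\ell*\Gamma)\quad(\ell\ge2).
\]
By Newton's theorem, these kernels are supported in $\overline B_1$ and $\overline B_{\ell/2}$ respectively. Moreover $\|K_0\|_{L^1}\lesssim1$ and $\|K_\ell\|_{L^1}\lesssim\ell$. For such a kernel $K$ we define
\begin{align*}
K\circledast F&:=\textstyle\sum_iK^i*F^i,&\cD&:=\nabla&&\text{if $F$ is curl-free},\\
(K\circledast F)^{ij}&:=K^j*F^i-K^i*F^j,&(\cD\Pi)^i&:=\textstyle\sum_j\partial_j\Pi^{ij}&&\text{if $F$ is divergence-free}.
\end{align*}
In both cases $\cD(K\circledast F)=(\nabla\cdot K)*F$. Hence
\begin{equation}\label{e.Pi}
\Pi^L[F]:=K_0\circledast F+\sum_{1\le\ell<L}K_{2\ell}\circledast[F]_\ell\qquad\text{satisfies}\qquad\cD\Pi^L[F]=F-[F]_L .
\end{equation}
For a smooth function $\eta$, the field $\cD(\eta\Pi^L[F])=\eta\cD\Pi^L[F]+\Pi^L[F]\nabla\eta$ satisfies the same differential constraint as $F$.

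\begin{lemma}\label{l.divcurl}
Let $1<s<\infty$. Let $I\in L^s(B_{R+\ell})^d$ be curl-free and let $J\in L^{s'}(B_{R+\ell})^d$ be divergence-free. Let $\chi$ be Lipschitz and supported in $\overline B_R$, and let $\varrho$ be a probability density supported in $\overline B_\ell$. Then
\[
\Big|\int\chi\,\big(I\cdot J-(\varrho*I)\cdot(\varrho*J)\big)\Big|\le3\ell\,\|\nabla\chi\|_{L^\infty}\|I\|_{L^s(B_{R+\ell})}\|J\|_{L^{s'}(B_{R+\ell})}.
\]
\end{lemma}

\begin{proof}
Write $I=\nabla v$, and let $|y|,|y'|<\ell$. Since $J$ is divergence-free,
\begin{multline*}
\int\chi\,I(\cdot-y')\cdot J(\cdot-y)-\int\chi\,I\cdot J\\
=-\int\big(v(\cdot-y')-v(\cdot-y)\big)\nabla\chi\cdot J(\cdot-y)+\int\big(\chi(\cdot+y)-\chi\big)I\cdot J .
\end{multline*}
The two terms are bounded by $2\ell$ and $\ell$ times the product of the norms, respectively. We integrate against $\varrho(y)\varrho(y')$.
\end{proof}

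\end{document}
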